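\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\pow}{pow}

\begin{document}
\title{Computing Circle Packings of Planar Graphs\\ in Nearly Linear Work and Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The radii in a circle packing of a planar graph solve a nonlinear Laplacian system, and the ratio $R$ between the largest and the smallest of them can be exponential in the size $n$ of the graph. We reduce this nonlinear system to $O(\log^{10}n+\log(1/\eps))$ linear Laplacian systems. As a result, all radii can be computed to relative error $\eps$ in $\Ot(n\log(1/\eps))$ work and $\Ot(\log(1/\eps))$ parallel depth, and to polynomially many bits in NC. This holds for circle packings of arbitrary planar graphs and for primal-dual packings of 3-connected planar graphs. The algorithm of Dong, Lee and Quanrud for triangulations takes $\Ot(n\log(R/\eps))$ time and $\Omega(\log R)$ sequential rounds. Our main tool is a stability theorem with no bound on the degrees: under any number of simultaneous local changes to the graph, the way in which the scales of the packing are nested is preserved up to polylogarithmic distortion.
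\end{abstract}

\section{Introduction}

A \emph{circle packing} of a simple planar graph $G$ assigns a closed disc to each vertex, so that the discs have disjoint interiors and two of them touch exactly when their vertices are adjacent.

\begin{theorem}[Koebe, Andreev, Thurston \cite{Koe,And,Thu}]
Every planar graph has a circle packing.
\end{theorem}

When $G$ is 3-connected, its faces can be given discs as well. We use the following normalization.

\begin{defn}[Regular Primal-Dual Circle Packing]\label{def:pd}
Let $G$ be a 3-connected plane graph whose outer face is a triangle $s_1s_2s_3$. A \emph{regular packing} of $G$ consists of a circle packing $\{D_v\}$ of $G$ and a disc $D_f$ for each bounded face $f$, such that:
\begin{enumerate}
\item joining the centers of tangent discs $D_u,D_v$ gives a straight-line drawing of $G$;
\item each bounded face $f$ of this drawing is a convex polygon circumscribed about $D_f$, and $D_f$ touches each side $uv$ at the point where $D_u$ touches $D_v$;
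\item the discs $D_{s_1},D_{s_2},D_{s_3}$ have radius $1$.
\end{enumerate}
\end{defn}

\begin{theorem}[\cite{BrS,Moh97}; see also \cite{FR}]\label{thm:exist}
The regular packing exists and is unique up to isometry.
\end{theorem}

Adding the exterior of the incircle of the outer triangle gives a primal-dual representation on the sphere, in which $G$ and its dual play symmetric roles. By Euler's formula one of these two graphs has a triangular face. Hence regular packings provide a primal-dual representation of every 3-connected planar graph. All other such representations are M\"obius images of it.

A packing is a discrete conformal map, determined by a nonlinear analogue of Laplace's equation. Linear Laplacian systems can be solved in nearly linear work and polylogarithmic depth \cite{PS}. We show that the nonlinear problem is no harder, up to polylogarithmic factors.

\subsection{Related Works and Applications}

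Circle packings approximate conformal maps \cite{RS} and yield planar separators \cite{MTTV}. Primal-dual packings give orthogonal drawings of a graph together with its dual, and convex polyhedra whose edges are tangent to a sphere \cite{BrS,FR}. The radii are in general not expressible by radicals \cite{BDEG}, so algorithms approximate them. Mohar \cite{Moh93,Moh97} did this in polynomial time. Iterative methods used in practice include \cite{CS,OSC,BZ}.

The logarithms of the radii minimize a convex function \cite{CdV,BoS}. For triangulations, Dong, Lee and Quanrud \cite{DLQ} proved that this function has condition number $n^{O(1)}$ at its minimum. Using the box-constrained Newton method of \cite{CMTV}, they obtained the running time $\Ot(n\log(R/\eps))$. Each step of that method changes a radius by a bounded factor, so it needs $\Omega(\log R)$ rounds. Already for nested triangles, $\log R=\Theta(n)$. They also conjectured that the spanning tree behind their conditioning bound exists for all 3-connected graphs.

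The minimization is dual to a convex-cost flow problem. The almost-linear-time flow algorithm of \cite{CKL} is therefore a natural route to a fast sequential algorithm, but it does not parallelize, and standard interior point methods use about $\sqrt n$ rounds of Laplacian solves. Polylogarithmic iteration counts are known for some special problems. A recent example is $M$-matrix scaling, treated by Liu, Sidford and Tu \cite{LST} following Vladu \cite{Vla}. We know of no earlier such bound for circle packing, and of no earlier algorithm for it that has both nearly linear work and polylogarithmic depth.

\subsection{Our Contribution}

We compute packings from coarse to fine, along a variant of Kirkpatrick's hierarchy \cite{Kir,DK}. From one level to the next, the logarithm of a radius can change by $\Theta(n)$. The coarse packing is therefore not a useful starting point for Newton's method. Two ingredients let us use it in a different way.

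The first is geometric (Theorem~\ref{thm:stable}). Given a connected set of discs and one disc in it, consider the logarithm of the ratio between the largest radius in the set and the radius of that disc. We prove that this quantity is preserved, up to polylogarithmic factors and additive terms, when many small pieces of the graph are replaced at once. The proof is a length--area argument in the tradition of \cite{RS,HS}. The difficulty is that a vertex of large degree can border discs of very many scales. We show that at most two discs do so at any one place, and that two such discs must cross at a right angle.

The second is algorithmic (Theorem~\ref{thm:guide}). The coarse packing tells us which edges have a negligible effect on the Hessian. After these are removed, it also gives a partition of the vertices into a tree of bags, on each of which the unknown log-radii vary only by a polylogarithmic amount. We then divide and conquer on this tree. By a maximum principle, the solutions of the subproblems combine to a point within polylogarithmic $\ell_\infty$-distance of the solution of the parent problem, however large $R$ is.

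\subsection{Our Result}

Let $A$ be a symmetric diagonally dominant matrix with nonpositive off-diagonal entries, $O(n)$ nonzero entries, and eigenvalues between $n^{-O(1)}$ and $n^{O(1)}$. A \emph{Laplacian solve} takes $A$ and a vector $y$, and returns $v$ with
\[
\norm{v-A^{-1}y}_A\le\tfrac1{100}\norm{A^{-1}y}_A,\qquad\text{where }\norm{v}_A^2=v^\top Av .
\]
Work and depth count arithmetic operations and evaluations of elementary functions on a PRAM. Precision is discussed in Section~\ref{sec:prec}. The notation $\Ot$ hides factors polynomial in $\log n$ and $\log\log(1/\eps)$.

\begin{theorem}\label{thm:main}
Let $G$ be a 3-connected plane graph with a triangular outer face and $n$ vertices, and let $0<\eps<1/2$. There is a deterministic algorithm that computes, for the regular packing of $G$,
\begin{enumerate}
\item every radius, with relative error at most $\eps$;
\item the vector between the centers of every two crossing circles, with relative error at most $\eps$;
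\item every center, with additive error at most $\eps$.
\end{enumerate}
It makes $O(\log^{10}n+\log(1/\eps))$ Laplacian solves, and otherwise uses
\[
\Ot(n\log(1/\eps))\ \text{work}\qquad\text{and}\qquad\Ot(\log(1/\eps))\ \text{depth}.
\]
With the randomized solver of \cite{PS}, these bounds hold for the whole computation, which then succeeds with high probability.
\end{theorem}

\begin{theorem}\label{thm:nc}
Given $G$ as above and an integer $m$, all radii can be computed with relative error $2^{-m}$, and all centers with additive error $2^{-m}$, deterministically with $(n+m)^{O(1)}$ bit operations and depth $\log^{O(1)}(n+m)$.
\end{theorem}

\begin{theorem}\label{thm:primal}
For any planar graph $G$ on $n$ vertices, the radii and centers of a circle packing of $G$, with all radii at most $1$, can be computed with the accuracy and within the bounds of Theorems~\ref{thm:main} and~\ref{thm:nc}.
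\end{theorem}

\begin{rem}
In \cite{DLQ} the centers are computed with additive error $\eps/R$. Such an output has $n\log(R/\eps)$ bits, and Theorem~\ref{thm:main} with $\eps/R$ in place of $\eps$ produces it within the same bound on the work as in \cite{DLQ}. Since $R\le n^{O(n)}$, Theorem~\ref{thm:nc} places this task in NC. Items 1 and 2 of Theorem~\ref{thm:main} describe the packing accurately at every scale without paying for $R$. We have not tried to optimize the exponent $10$.
\end{rem}

\section{Solution Characterization}

From now on, $n$ is an upper bound on the number of discs in every packing under consideration, and we assume that it exceeds a suitable absolute constant. This changes $n$ only by a constant factor. Logarithms are natural, and $\B(p,\ell)$ is the closed disc with center $p$ and radius $\ell$.

\subsection{Angle Graph}

The \emph{angle graph} $\hat H$ of $G$ joins each vertex to each face that contains it. It is a quadrangulation of the sphere, with one face for each edge of $G$. Deleting the vertex $f_\infty$ that represents the outer face gives the \emph{reduced angle graph} $H$, which is bipartite and has at most $2n$ edges. We call $s_1,s_2,s_3$ \emph{outer} and the other vertices of $H$ \emph{inner}. We identify a vertex $a$ of $H$ with its disc $D_a$ in the regular packing, and write $p_a$ for its center and $r_a$ for its radius. The word \emph{adjacent} always refers to the angle graph.

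Let $\Delta$ be the triangle spanned by the outer centers. A \emph{contact point} is a point at which $D_u$ touches $D_v$ for an edge $uv$ of $G$. For $ab\in E(H)$, the two circles cross orthogonally in two contact points. With $p_a$ and $p_b$, these span a kite contained in $D_a\cup D_b$. The kites tile $\Delta$. Those at $a$ form a polygon that contains $D_a\cap\Delta$ and whose boundary meets the circle $\partial D_a$ only at contact points. The following properties can be read off from this tiling.
\begin{enumerate}
\item[(P1)] Non-adjacent discs have disjoint interiors. Hence no disc contains the center of another, and no point is interior to three discs.
\item[(P2)] The discs cover $\Delta$, and the outer discs cover $\partial\Delta$. Inner discs lie in $\Delta$ and have radius less than $1$.
\item[(P3)] Two discs that share a point other than a contact point are adjacent. The discs through a contact point are the corners, other than $f_\infty$, of a face of $\hat H$. Hence the discs that meet a connected subset of $\Delta$ form a connected set in $H$.
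\item[(P4)] If two discs meet, the segment between their centers lies in their union, and meets other discs only at contact points.
\end{enumerate}
The neighbours of an inner vertex $a$ divide $\partial D_a$ into arcs. The arc in $D_b$ has length $2r_a\arctan(r_b/r_a)\le2r_b$, and so
\begin{equation}\label{eq:angle}
\sum_{b\,:\,ab\in E(H)}\arctan\frac{r_b}{r_a}=\pi .
\end{equation}

For $c\ne b$, the rays from $p_b$ that meet $D_c$ fill an angle of at most $\pi r_c/|p_c-p_b|<\pi$. Given $\ell\ge r_b$, define the \emph{weights seen from $b$ up to scale $\ell$} as follows: $\rho(b)=1$; $\rho(c)=r_c/|p_c-p_b|$ if $c\neq b$ and $D_c$ meets $\B(p_b,2\ell)$; and $\rho(c)=0$ otherwise.

\begin{lemma}\label{lem:view}
\begin{enumerate}
\item[(a)] If $u,v\ne b$ are adjacent, the rays from $p_b$ that meet $D_u\cup D_v$ fill an angle of at most $3\pi/2$.
\item[(b)] $\sum_c\rho(c)^2=O(1+\log(\ell/r_b))$.
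\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $|p_u-p_v|^2=r_u^2+r_v^2\le|p_u-p_b|^2+|p_v-p_b|^2$. So the directions from $p_b$ to the two centers differ by at most $\pi/2$.

(b) By (P1) and comparison of areas, only $O(1)$ discs of radius greater than $\ell$ meet $\B(p_b,2\ell)$. For any other $c\ne b$ of positive weight, consider the disc $\B(p_c,r_c/2)$. It lies in the annulus $r_b/2\le|q-p_b|\le4\ell$, and the integral of $|q-p_b|^{-2}$ over it is at least $\pi\rho(c)^2/9$. These discs cover each point at most twice, and the integral over the annulus is $2\pi\log(8\ell/r_b)$.
\end{proof}

\subsection{Large Discs Near a Small Disc}

Put $K=4000n^2$. The next lemma says that the channel between two large non-adjacent discs cannot hold a very small disc, because too many discs would be needed to fill it.

\begin{lemma}\label{lem:two}
Let $d\ge r_b$. Any two discs of radius at least $Kd$ within distance $d$ of $p_b$ are adjacent. In particular, there are at most two such discs.
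\end{lemma}
\begin{proof}
Rescale so that $d=1$, and suppose that $u,v$ are non-adjacent discs as in the statement. Write $\pow_a(q)=|q-p_a|^2-r_a^2$ and $\kappa=1/r_u+1/r_v\le2/K$. For a suitable point $q_0$,
\[
\phi(q):=\frac{\pow_u(q)}{2r_u}+\frac{\pow_v(q)}{2r_v}=\phi_0+\frac\kappa2|q-q_0|^2,
\qquad
\phi_0=\frac{|p_u-p_v|^2-(r_u+r_v)^2}{2(r_u+r_v)}\ge0 .
\]
Since $\phi(p_b)\le3$, we have $\phi_0\le3$ and $|p_b-q_0|\le\sqrt{6/\kappa}$.

Take coordinates $(\xi,\eta)$ in which the radical axis of $u,v$ is $\eta=0$ and their line of centers is $\xi=0$. By symmetry we may assume that $p_b=(\xi_b,\eta_b)$ with $\xi_b,\eta_b\ge0$, and that $p_u=(0,\eta_u)$ with $\eta_u\ge r_u$. Then $D_v$ lies in $\eta\le0$, so $\eta_b\le1$. Let $\sigma$ be the segment of length $\kappa^{-1/2}$ that starts at $p_b$ and runs in the direction $(1,0)$. It misses $D_u$ and $D_v$. For $q\in\sigma$ we have $|q-q_0|\le3.5\kappa^{-1/2}$, and therefore
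\[
\phi(q)\le10\qquad\text{and}\qquad\kappa|q-q_0|\le1/2 .
\]
We claim that every disc $c$ meeting $\sigma$ has $r_c\le20$.

Suppose first that $c$ is not adjacent to both $u$ and $v$. By (P1), $\phi(p_c)\ge r_c+\kappa r_c^2/2$. For $q\in D_c\cap\sigma$, on the other hand,
\[
\phi(p_c)\le\phi_0+\frac\kappa2(|q-q_0|+r_c)^2\le\phi(q)+\frac{r_c}2+\frac{\kappa r_c^2}2 .
\]
Thus $r_c\le20$.

Now suppose that $c\ne b$ is adjacent to both. Let $h=\eta_u^2-r_u^2$. Orthogonality gives $p_c=(\xi_c,0)$ and $r_c^2=\xi_c^2+h$. Hence $\pow_c(\xi,\eta_b)=\xi^2-2\xi_c\xi+\eta_b^2-h$. This quadratic in $\xi$ is positive at $\xi_b$. If $D_c$ meets $\sigma$, then both of its roots exceed $\xi_b$, so $\eta_b^2-h>\xi_b^2$. But $p_b\notin D_u$ gives $\xi_b^2+\eta_b^2+h>2\eta_b\eta_u\ge2\eta_b^2$, which is the opposite inequality. This proves the claim.

The outer discs have radius at least $r_u>20$, so $\sigma$ misses them and stays in $\Delta$. It is thus covered by at most $n$ discs of diameter at most $40$. However, its length is at least $\sqrt{K/2}>40n$.
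\end{proof}

We deduce a version of the Ring Lemma \cite{RS}. In contrast with the version for primal-dual packings in \cite{HN}, it does not restrict the degrees of the neighbours. The price is a bound that is polynomial in $n$.

\begin{lemma}\label{lem:ring}
Let $u$ be an inner vertex of degree at most $k$. If $d\ge r_b$ and $D_u$ is within distance $d$ of $p_b$, then $r_u\le(4kK)^{k+1}d$.
\end{lemma}
\begin{proof}
We may assume $b\ne u$. We first find a contact point on $\partial D_u$ within distance $2d$ of $p_b$. Let $q$ be the point of $\partial D_u$ closest to $p_b$. It lies on the arc of some neighbour $c$. If $c=b$, either end of this arc will do. Otherwise, let $\theta$ be the angle at $p_u$ between $q$ and the nearer end of the arc. Then $D_c$ contains the disc orthogonal to $\partial D_u$ that cuts out the arc of half-angle $\theta$ around $q$. That disc contains the outward normal segment at $q$ of length $r_u(\sec\theta+\tan\theta-1)\ge r_u\theta$. As $p_b\notin D_c$, we get $r_u\theta\le d$, so the nearer end will do.

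Let $Q=4kK$ and suppose $r_u>Q^{k+1}d$. For some $s\in\{d,Qd,\dots,Q^kd\}$, no neighbour of $u$ has its radius in $(s,Qs]$. The neighbours of radius at most $s$ contribute less than $\pi/2$ in total to \eqref{eq:angle}, and every other neighbour contributes less than $\pi/2$. So at least two neighbours have radius greater than $Qs$. Starting at the contact point found above, walk along $\partial D_u$ in each direction to the first such neighbour. This gives two distinct discs of radius greater than $4ksK$, both within distance $2d+2ks\le4ks$ of $p_b$. They are non-adjacent because $H$ is bipartite, contradicting Lemma~\ref{lem:two}.
\end{proof}

\subsection{Existence of a Good Spanning Tree}

Call an edge of $H$ \emph{good} if the ratio of the radii of its ends is at most $6n^2K=O(n^4)$. For regular packings, the following lemma proves the spanning tree conjecture of \cite{DLQ} with this threshold in place of $2n$. Any polynomial threshold suffices for us.

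\begin{lemma}\label{lem:good}
Every inner vertex is joined to an outer vertex by a path of good edges. In particular, $R\le n^{O(n)}$.
\end{lemma}
\begin{proof}
It suffices to join each inner disc $b$ to a strictly larger disc by good edges. The rays from $p_b$ that meet some disc of radius less than $r_b/(2n)$ fill an angle of less than $\pi/2$. By Lemmas~\ref{lem:two} and~\ref{lem:view}(a), the discs of radius at least $3nKr_b$ within distance $3nr_b$ of $p_b$ block an angle of at most $3\pi/2$. Choose a ray that misses all of these discs, and follow it for length $3nr_b$ or until it reaches $\partial\Delta$. The discs that it meets form a connected set in $H$, and all edges between them are good. One of them is larger than $D_b$: either we have reached an outer disc, or at most $n$ discs cover a segment of length $3nr_b$.
\end{proof}

\subsection{Stability under Local Changes}

In this subsection $H$ and $H'$ are two reduced angle graphs. Primed symbols refer to the regular packing of $H'$. Let $k$ be an absolute constant, to be fixed by the construction in Section~\ref{sec:hier}.

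\begin{defn}\label{def:rel}
The graphs $H$ and $H'$ are \emph{related} if there are disjoint nonempty sets $P_1,\dots,P_m$ of inner vertices of $H$, and disjoint nonempty sets $P'_1,\dots,P'_m$ of inner vertices of $H'$, called \emph{patches}, such that:
\begin{enumerate}
\item Deleting the patches from $H$ and from $H'$ leaves the same graph, with the same outer vertices. Its vertices are called \emph{anchors}.
\item Each patch is connected and has at most $k$ vertices, all of degree at most $k$. No edge joins two different patches.
\item If an anchor $u$ is adjacent to $P_i$ or to $P_i'$, then $D_u$ meets a disc of $P_i$, and $D'_u$ meets a disc of $P'_i$.
\end{enumerate}
A \emph{cluster} is a single anchor or a set $P_i\cup P'_i$. For a set $C$ of vertices of either graph, $[C]$ is the union of the clusters that meet $C$.
\end{defn}

The definition immediately gives the following \emph{transfer property}: if $C$ is connected in $H$ or in $H'$, then the discs of $[C]$ have connected union in each of the two packings.

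\begin{theorem}[Stability]\label{thm:stable}
Let $H,H'$ be related, and let $C$ be connected in one of them. Let $b\in V(H)$ and $b'\in V(H')$ belong to the same cluster of $[C]$, and put
\[
\delta=\max_{a\in[C]\cap V(H)}\log\frac{r_a}{r_b},\qquad
\delta'=\max_{a\in[C]\cap V(H')}\log\frac{r'_a}{r'_{b'}} .
\]
Then $\delta'\le O(\log^2n)\cdot(\delta+\log n)$.
\end{theorem}

\begin{proof}
Let $M=2(4kK)^{k+1}=n^{O(1)}$. We may assume $\delta'>2\log M$. Then $b'$, and hence $b$, is inner. Put
\[
o=p_b,\qquad o'=p'_{b'},\qquad \ell=2nr_be^{\delta},\qquad \ell'=r'_{b'}e^{\delta'}\le1 .
\]
Let $\rho$ be the weights seen from $b$ up to scale $\ell$, and $\rho'$ those seen from $b'$ up to scale $\ell'$. By the transfer property, the discs of $[C]$ in the packing of $H$ lie in $\B(o,\ell)$.

We begin in the packing of $H'$. Let $\gamma_t$ be the circle of radius $t$ about $o'$. Let $J$ be the set of $t\in(r'_{b'},\ell'/M)$ for which $\gamma_t$ contains no contact point. Then $\int_Jdt/t\ge\delta'/2$. For $t\in J$, define
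\begin{itemize}
\item $X_t$, the set of discs of radius at least $Mt$ within distance $t/10$ of $o'$;
\item $\alpha_t$, the part of $\gamma_t$ outside the discs of $X_t$;
\item $W_t$, the set of discs that meet $\alpha_t$.
\end{itemize}
By Lemmas~\ref{lem:two} and~\ref{lem:ring}, the set $X_t$ is empty, a single anchor, or two adjacent anchors. It does not contain $b$.

\begin{claim}\label{cl:sep}
The set $W_t$ is connected in $H'$, and each vertex of $X_t$ has a neighbour in $W_t$. Suppose that a set of discs of $H'$ has connected union and contains both $b'$ and a disc of radius greater than $t$. Then it has a member in $W_t\cup X_t$.
\end{claim}
\begin{proof}
First, $\gamma_t\subset\Delta$. Otherwise some point of $\partial\Delta$ is within distance $t$ of $o'$. That point lies in an outer disc and $o'$ does not, so the point is within $t$ of the midpoint of a side of $\Delta$. Two outer discs are then within $2t$ of $o'$. Since $2Kt\le1$, this contradicts Lemma~\ref{lem:two}.

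For $u\in X_t$, put $d_u=|p'_u-o'|$ and $e_u=d_u^2-(r'_u)^2$. Then $0<e_u\le td_u/5$. The arc $\gamma_t\cap D'_u$ is centered on the direction of $p'_u$. The cosine of its half-angle is $(t^2+e_u)/(2td_u)$, which lies in $(0,1/2)$. If $X_t=\{u,v\}$, then orthogonality shows that the cosine of the angle $p'_uo'p'_v$ is $(e_u+e_v)/(2d_ud_v)$, which also lies in $(0,1/2)$. All these angles are thus between $\pi/3$ and $\pi/2$. So the two arcs overlap, neither contains the other, and they do not cover $\gamma_t$.

It follows in every case that $\alpha_t$ is nonempty and connected, and has an endpoint on each circle of $X_t$. Each endpoint lies in a disc of $W_t$, so (P3) gives the first assertion.

For the second, take a chain of successively intersecting discs in the set, from $b'$ to the disc of radius greater than $t$. The polygonal line through their centers starts at $o'$ and, by (P1), ends outside $\gamma_t$. It therefore crosses $\gamma_t$. The crossing point lies in a disc of $W_t\cup X_t$, and by (P4) that disc belongs to the chain.
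\end{proof}

We now pass to the packing of $H$. Let $Y_t=[W_t]\cap V(H)$.

\begin{claim}\label{cl:len}
$\sum_{c\in Y_t}\rho(c)\ge1/10$.
\end{claim}
\begin{proof}
Suppose not. In particular, $b\notin Y_t$. The discs of $Y_t$ have connected union by the transfer property. This union meets $\B(o,\ell)$. Indeed, Claim~\ref{cl:sep} shows that $[C]$ has a member in $W_t\cup X_t$. If that member is in $W_t$, its cluster lies in both $[C]$ and $[W_t]$. Otherwise it is an anchor with a neighbour in $W_t$, and then its disc lies in $\B(o,\ell)$ and meets a disc of $Y_t$.

Consider the circles about $o$ with radius in $(\ell,2\ell)$. If a disc $c\ne b$ meets any of them, then $\rho(c)\ge r_c/(2\ell+r_c)$, and the radii of those that it meets form a set of measure at most $\min(\ell,2r_c)\le6\ell\rho(c)$. So one of these circles misses all discs of $Y_t$. By connectedness, all discs of $Y_t$ lie in $\B(o,2\ell)$.

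The discs of $Y_t$ therefore block an angle of at most $\pi/10$ at $o$. If $X_t$ consists of two anchors, they are also adjacent in $H$, so the discs of $X_t$ block at most $3\pi/2$ by Lemma~\ref{lem:view}(a). Hence some ray from $o$ misses all discs of $Y_t\cup X_t$. Let $Z$ be the set of discs that it meets on its way to $\partial\Delta$. Then $Z$ is connected in $H$ and contains $b$ and an outer vertex. By the transfer property and Claim~\ref{cl:sep}, $[Z]$ has a member in $W_t\cup X_t$. The cluster of this member contains a vertex of $Z$, which then belongs to $Y_t\cup X_t$. This is a contradiction.
\end{proof}

For $c\in V(H')$, let $\tau(c)$ be the integral of $dt/t$ over those $t\in J$ with $c\in W_t$. It vanishes if $c=b'$ or $\rho'(c)=0$. If $0<\rho'(c)\le1/2$, then
\[
\tau(c)\le\log\frac{1+\rho'(c)}{1-\rho'(c)}\le3\rho'(c).
\]
Suppose that $\rho'(c)>1/2$, and let $d$ be the distance from $o'$ to $D'_c$. If $c\in W_t$, then $d\le t\le3r'_c$. Moreover $c\notin X_t$, so $t<10d$ or $t>r'_c/M$. This gives $\tau(c)\le\log(30M)$. In all cases, $\tau(c)\le O(\log n)\rho'(c)$.

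Integrate Claim~\ref{cl:len} over $J$ against $dt/t$. A cluster has at most $k$ vertices in each graph, so Cauchy--Schwarz and Lemma~\ref{lem:view}(b) give
\begin{align*}
\frac{\delta'}{20}
&\le\sum_{\text{clusters }P}\Big(\sum_{c\in P\cap V(H)}\rho(c)\Big)\Big(\sum_{c\in P\cap V(H')}\tau(c)\Big)\\
&\le k\,\norm\rho_2\norm\tau_2
\le O(\log n)\sqrt{(\delta+\log n)\,\delta'} .\qedhere
\end{align*}
\end{proof}

The algorithm uses this theorem only through the following notion. Write $x^*_a=\log r_a$, and let $\Lambda$ be a sufficiently large constant multiple of $\log^2n$.

\begin{defn}\label{def:guide}
A \emph{guide} for $H$ is a vector $\hat x\in\R^{V(H)}$, nonpositive and zero on the outer vertices, with the following property. For every connected set $C$ and every $b\in C$, the numbers $\delta=\max_Cx^*-x^*_b$ and $\hat\delta=\max_C\hat x-\hat x_b$ satisfy
\[
\delta\le\Lambda(\hat\delta+\log n)\qquad\text{and}\qquad\hat\delta\le\Lambda(\delta+\log n).
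\]
\end{defn}

\begin{corollary}\label{cor:guide}
Let $H,H'$ be related. Suppose that $x'\le0$ approximates the log-radii of $H'$ with additive error $1$ and is zero on the outer vertices. For $c\in V(H)$, set $\hat x_c=x'_{c'}$, where $c'$ is any vertex of $H'$ in the cluster of $c$. Then $\hat x$ is a guide for $H$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:ring}, applied along the edges of a patch, the log-radii within a patch differ by $O(\log n)$. Now apply Theorem~\ref{thm:stable} twice, exchanging the roles of the two graphs.
\end{proof}

\section{Computing the Primal-Dual Circle Packing}

Call a deterministic procedure \emph{fast} if it takes $\Ot(n)$ work and polylogarithmic depth. There are standard fast procedures for sorting, connected components, maximum spanning trees, pointer jumping, and sums over subtrees or root paths \cite{JaJ}. The same holds for maximal independent sets in graphs of bounded degree \cite{GPS}, and for straight-line grid drawings of planar graphs \cite{FHKR}.

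\subsection{Convex Formulation}

A \emph{network} is a connected loopless multigraph with $O(n)$ edges, a \emph{ground} vertex, and demands $\beta_a$ that sum to zero. For a parameter $\mu\ge0$, define the odd increasing function
\[
\psi(y)=\arctan(e^y)-\frac\pi4+\mu y,\qquad\psi'(y)=\frac1{2\cosh y}+\mu .
\]
Given potentials $x$, the \emph{current} from $a$ to $b$ along an edge $ab$ is $\psi(x_a-x_b)$. Put
\[
F_a(x)=\sum_{\text{edges }ab}\psi(x_a-x_b)-\beta_a .
\]
A \emph{solution} is a zero of $F$. In a solution, the total current leaving a set $S$ equals $\sum_{a\in S}\beta_a$. Unless stated otherwise, we fix the potential of the ground at $0$ and omit that coordinate.

The map $F$ is the gradient of a convex function. Its Jacobian is the grounded Laplacian with edge weights $\psi'(x_a-x_b)$. If the edges of weight at least $w$ connect the network, its smallest eigenvalue is $\Omega(w/n^2)$, by Cauchy--Schwarz along paths to the ground. In particular, there is a unique solution when $\mu>0$.

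Identify the three outer vertices of $H$ to form the ground. Set $\mu=0$, and $\beta_a=\frac\pi4\deg a-\pi$ for inner $a$. By \eqref{eq:angle}, $x^*$ is a solution of this network, which we call $\cN$. This is the formulation of \cite{CdV,BoS,DLQ}.

\subsection{Solving from a Warm Start}

The two lemmas in this subsection use no geometry. Fix a vector $x^0$, and for $\lambda\ge0$ write $F_\lambda(x)=F(x)+\lambda(x-x^0)$. The first lemma uses quadratic extension of the objective, as in \cite{BCLL}.

\begin{lemma}\label{lem:local}
Suppose that $F_\lambda(z)=0$, and that we are given $\bar x$ with $\norm{\bar x-z}_\infty\le1/2$. Suppose also that the Jacobian $A$ of $F_\lambda$ at $\bar x$ has eigenvalues between $n^{-O(1)}$ and $n^{O(1)}$. Then $z$ can be found with $\ell_\infty$-error $\eps$ by $O(\log(n/\eps))$ Laplacian solves.
\end{lemma}
\begin{proof}
On each edge $ab$, keep $\psi$ on the interval of radius $1$ about $\bar x_a-\bar x_b$, and extend it by its tangent lines outside this interval. The resulting map $\bar F$ still vanishes at $z$. Since $|(\log\psi')'|\le1$, we have $\bar F(x)=A_x(x-z)$ for a symmetric matrix $A_x$ with $e^{-1}A\preceq A_x\preceq eA$.

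Start from $\bar x$ and iterate $x\leftarrow x-v/e$, where $v$ is the result of a Laplacian solve for $A$ and $\bar F(x)$. Each step multiplies $\norm{x-z}_A$ by at most $1-e^{-2}+1/100<0.9$.
\end{proof}

The linear dependence on an $\ell_\infty$-distance in the next lemma goes back to \cite{CMTV,ALOW}. To obtain it from Laplacian solves alone, we follow a regularization path whose speed is bounded by the maximum principle. This is in the spirit of the $\ell_\infty$ path following of \cite{LST}.

\begin{lemma}\label{lem:warm}
Let $z$ be the solution of a network with $\mu=n^{-8}$. Given $x^0$ and $L$ with $\norm{x^0-z}_\infty\le L$ and $1\le L\le n^{O(1)}$, we can find $z$ with $\ell_\infty$-error $1/8$ by $O(L\log^2n)$ Laplacian solves.
\end{lemma}
\begin{proof}
Let $z(\lambda)$ be the zero of $F_\lambda$. If $x-x'$ has a positive maximum at $a$, then $a$ is not the ground, and $F_a(x)\ge F_a(x')$. We apply this observation three times. Negative minima are handled symmetrically.

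At a positive maximum of $z(\lambda)-z$, it gives $z_a(\lambda)\le x^0_a$. Hence $\norm{z(\lambda)-z}_\infty\le L$, and so $\norm{z(\lambda)-x^0}_\infty\le2L$.

Next let $\lambda=(1+\frac1{8L})\lambda'$. At a positive maximum of $z(\lambda')-z(\lambda)$ it gives $\lambda'(z_a(\lambda')-x^0_a)\le\lambda(z_a(\lambda)-x^0_a)$. Hence
\[
\norm{z(\lambda')-z(\lambda)}_\infty\le\frac{\lambda-\lambda'}{\lambda'}\cdot2L=\frac14 .
\]

Finally, applied to $z(\lambda)-x^0$, it gives $\norm{z(\lambda)-x^0}_\infty\le\norm{F(x^0)}_\infty/\lambda=O(nL/\lambda)$.

Thus $x^0$ is within $1/4$ of $z(\lambda)$ for some $\lambda=n^{O(1)}$. Divide $\lambda$ repeatedly by $1+\frac1{8L}$, and restore the error to $1/4$ each time by Lemma~\ref{lem:local}. After $O(L\log n)$ stages, $\lambda$ is below any prescribed inverse polynomial. The Jacobian of $F$ is everywhere at least $n^{-O(1)}I$, and $\norm{F(z(\lambda))}_\infty\le2\lambda L$. So at that point $\norm{z(\lambda)-z}_\infty\le1/4$. One more application of Lemma~\ref{lem:local}, with $\lambda=0$, finishes the proof.
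\end{proof}

\subsection{Solving from a Guide}

\begin{theorem}\label{thm:guide}
Given a guide for $H$, we can find $x^*$ with $\ell_\infty$-error $1/2$ by $O(\log^9n)$ Laplacian solves and polylogarithmically many fast procedures.
\end{theorem}

We prove this in three steps. Let $\hat x$ be the guide, and put
\[
\Theta=9\Lambda\log n,\qquad\omega=\Lambda(\Theta+\log n)+1=O(\log^5n).
\]
The \emph{oscillation} of a vector on a set is the difference between its maximum and its minimum there.

\paragraph{Step 1: removing long edges.}
Call an edge $ab$ \emph{long} if $|\hat x_a-\hat x_b|>\Theta$, and \emph{short} otherwise. Apply Definition~\ref{def:guide} with $C=\{a,b\}$. If $\hat x_a-\hat x_b>\Theta$, then $x^*_a-x^*_b>8\log n$, so the current from $a$ to $b$ is within $n^{-8}$ of $\pi/4$. If $ab$ is short, then $|x^*_a-x^*_b|\le\omega-1$. Good edges are not long, so the short edges connect $\cN$ by Lemma~\ref{lem:good}.

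Form a network $\widetilde\cN$ from $\cN$ as follows. Delete each long edge $ab$, where $\hat x_a>\hat x_b$; subtract $\pi/4$ from $\beta_a$ and add $\pi/4$ to $\beta_b$. Then set $\mu=n^{-8}$. Let $\tilde x$ be the solution of $\widetilde\cN$.

\begin{lemma}\label{lem:perturb}
$\norm{\tilde x-x^*}_\infty\le1/4$.
\end{lemma}
\begin{proof}
The residual of $x^*$ in $\widetilde\cN$, including the ground coordinate, has $\ell_1$-norm at most $4\omega n^{-7}$. Let $u=\tilde x-x^*$. Consider an edge $ab$ of $\widetilde\cN$ with $u_a>u_b$, and let $S=\{c:u_c\ge u_a\}$. On every edge leaving $S$, the current of $\tilde x$ exceeds that of $x^*$. The total excess is at most $4\omega n^{-7}$, and hence so is the excess on $ab$. If $ab$ is good, then $\psi'=\Omega(n^{-4})$ within distance $1$ of $x^*_a-x^*_b$. Therefore $u_a-u_b=O(\omega n^{-3})$. Summing along good paths to the ground gives $\norm u_\infty=O(\omega n^{-2})\le1/4$.
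\end{proof}

\paragraph{Step 2: a tree of bags.}
We use a layering partition, as in \cite{BCD}. Put the vertex $a$ in layer $\lfloor-\hat x_a/\Theta\rfloor$. An edge of $\widetilde\cN$ joins equal or consecutive layers. For each $j\ge0$ and each component of the subgraph of $\widetilde\cN$ induced by the layers $\ge j$, the vertices of that component in layer $j$ form a \emph{bag}.

\begin{lemma}\label{lem:bags}
Contracting the bags, and discarding loops and parallel edges, gives a tree. The oscillation of $\tilde x$ is at most $\omega$ on each bag and on each edge of $\widetilde\cN$. The bags can be found by a fast procedure.
\end{lemma}
\begin{proof}
Layer $0$ is a single bag, and edges within a layer stay within a bag. A component of the layers $\ge j+1$ lies in a single component of the layers $\ge j$. It has an edge to layer $j$ because $\widetilde\cN$ is connected. So every bag in layer $j+1$ is joined to exactly one bag in layer $j$, and we get a tree.

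For a bag in layer $j\ge1$, let $C$ be the component that defines it. For layer $0$, let $C=V(H)$. In both cases $C$ is connected in $H$, and $\max_C\hat x-\hat x_b\le\Theta$ for every $b$ in the bag. Hence $0\le\max_Cx^*-x^*_b\le\omega-1$. Together with Step 1 and Lemma~\ref{lem:perturb}, this gives both bounds on the oscillation.

To find the bags, weight each edge by the smaller layer number of its ends. Compute a maximum spanning tree and root it at the ground. For every $j$, the layers $\ge j$ have the same components in this tree as in $\widetilde\cN$. So the bag of a vertex $a$ in layer $j$ is determined by $j$ and by the highest ancestor of $a$ that can be reached within the layers $\ge j$. These ancestors are found by pointer jumping.
\end{proof}

\paragraph{Step 3: divide and conquer.}
Let $\cS$ be a connected set of bags in the tree. Each component of the tree minus $\cS$ contains exactly one bag joined to $\cS$, which we call a \emph{boundary bag} of $\cS$. Obtain the network $\cN_\cS$ from $\widetilde\cN$ by contracting each such component to one vertex, adding up its demands and deleting loops. Let $x^\cS$ be a solution of $\cN_\cS$, regarded as a function on the vertices of $\widetilde\cN$. Let $\cS^+$ be the union of the bags of $\cS$ and its boundary bags.

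\begin{lemma}\label{lem:holes}
If $\cS$ has $h$ boundary bags, the oscillation of $x^\cS-\tilde x$ on $\cS^+$ is at most $h\omega$.
\end{lemma}
\begin{proof}
Let $u=x^\cS-\tilde x$. On each boundary bag $x^\cS$ is constant, so the values of $u$ lie in an interval of length $\omega$. If the lemma fails, there is a number $\theta$, strictly between the minimum and the maximum of $u$ on $\cS^+$, that lies in none of these $h$ intervals.

Let $S$ consist of the vertices in bags of $\cS$ with $u>\theta$, together with the contracted components whose boundary bag has $u>\theta$. Then $S$ is a nonempty proper set of vertices in both networks. So $x^\cS$ and $\tilde x$ send the same total current out of $S$, namely its total demand. But every edge leaving $S$ has both ends in $\cS^+$, and $u$ strictly decreases along it. On each such edge, $x^\cS$ sends strictly more current than $\tilde x$. There is at least one such edge, so this is a contradiction.
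\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:guide}]
Form the centroid decomposition of the tree of bags. That is, starting with the whole tree, remove from the current subtree $\cS$ a bag $B$ that leaves components of at most half the size, and recurse on these \emph{children}. The recursion has at most $h=\lfloor\log_2n\rfloor+1$ levels. Every boundary bag of a subtree was removed at one of its ancestors, so each subtree has at most $h$ boundary bags.

We compute the solutions $x^\cS$ with error $1/8$, from the bottom up. Ground $\cN_\cS$ at a vertex $b_0\in B$. For each child $\cS'$, the bag $B$ is a boundary bag, and we shift the computed $x^{\cS'}$ so that it vanishes on $B$. Define a starting point $x^0$ for $\cN_\cS$ as follows.
\begin{itemize}
\item On each child $\cS'$, and on the contracted vertices of $\cN_\cS$ joined to it, use the shifted $x^{\cS'}$.
\item On $B$, and on the contracted vertices joined to $B$, use $0$.
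\end{itemize}
By Lemma~\ref{lem:holes}, the exact vectors $x^\cS$ and (after the shift) $x^{\cS'}$ are within $h\omega$ of $\tilde x-\tilde x_{b_0}$ on $\cS^+$ and $(\cS')^+$, respectively. By Lemma~\ref{lem:bags}, $|\tilde x-\tilde x_{b_0}|\le2\omega$ on $B$ and at some vertex of each bag joined to $B$. Consequently,
\[
\norm{x^0-x^\cS}_\infty\le(2h+2)\omega+1=O(\log^6n).
\]

Subtrees on the same level of the recursion are disjoint and not joined to each other. So each edge of $\widetilde\cN$ occurs in at most one of their networks. Identifying their grounds gives a single network with $O(n)$ edges, to which we apply Lemma~\ref{lem:warm}. This takes $O(\log^8n)$ solves per level. The centroids, the contracted networks and the starting points of a level are found by fast procedures.

At the top level $\cN_\cS=\widetilde\cN$. After shifting the result to vanish at the original ground, we have $\tilde x$ with error $1/4$. By Lemma~\ref{lem:perturb}, this gives $x^*$ with error $1/2$.
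\end{proof}

\subsection{A Hierarchy of Angle Graphs}\label{sec:hier}

It remains to produce guides. We coarsen $H$ while preserving adjacency and non-adjacency between the surviving vertices. This matters for Theorem~\ref{thm:stable}: the corner between two crossing discs can hold exponentially small discs, whereas by Lemma~\ref{lem:two} the channel between non-adjacent discs cannot.

We use the following standard fact \cite{MS,BGG}. A simple quadrangulation of the sphere with at least six vertices is the angle graph of a 3-connected plane graph if and only if each of its 4-cycles bounds a face.

\begin{lemma}\label{lem:hier}
A fast procedure constructs reduced angle graphs $H=H_0,H_1,\dots,H_m$ of 3-connected plane graphs with outer triangle $s_1s_2s_3$, such that $m=O(\log n)$, each $H_j$ has size $O(|V(H)|)$, $H_m$ has constant size, and consecutive graphs are related. It also finds their patches.
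\end{lemma}

\begin{proof}
\emph{Triangulations.} Let $T_0$ be the simple triangulation with vertex set $V(H)$ and edge set $E(H)\cup E(G)$. Draw it with straight lines. We \emph{protect} $s_1,s_2,s_3$, the three bounded faces of $G$ along the outer triangle, and the three extreme vertices of the drawing.

We obtain $T_{j+1}$ from $T_j$ by deleting an independent set $I_j$ of unprotected vertices of degree at most $11$, and triangulating each hole by straight diagonals. The drawing serves only to keep every $T_j$ simple. Edges between surviving vertices are never deleted.

An edge of $G$ is \emph{intact} in $T_j$ if all corners of its face in $\hat H$, other than $f_\infty$, survive. The three outer edges are always intact. Any other intact edge is the diagonal of an \emph{intact quadrilateral}, whose two halves are faces of $T_j$.

We choose $I_j$ maximal subject to one more condition: it contains no two corners of the same intact quadrilateral. At least half of the vertices have degree at most $11$, and each of them conflicts with at most $22$ others. So $I_j$ is found by a fast procedure, and $|I_j|\ge(|V(T_j)|/2-9)/23$. We stop when fewer than $36$ vertices remain, which takes $O(\log n)$ rounds.

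\emph{Angle graphs.} We construct $H_j$ from $T_j$ in three steps.
\begin{enumerate}
\item Keep the edges that belong to $H$, and delete the intact edges.
\item Replace each remaining edge by a path of length $3$ or $4$, choosing the length that respects the bipartition of $H$.
\item Each triangle of $T_j$ without an intact side has now become an even cycle $v_1\dots v_{2l}$, where $3\le l\le6$. \emph{Fill} it by inserting a cycle $w_1\dots w_{2l}$, the edges $v_iw_i$, and a central vertex adjacent to $w_2,w_4,\dots,w_{2l}$.
\end{enumerate}
In particular, $H_0=H$. Adding $f_\infty$ and its three edges to $H_j$ gives a simple quadrangulation of the sphere. We check that its 4-cycles bound faces.

A 4-cycle inside a filling passes through the central vertex and three consecutive $w_i$, so it bounds a face. A 4-cycle that enters and leaves a filling does so by two edges $v_iw_i$ and $v_{i'}w_{i'}$, where $v_i\ne v_{i'}$. Then $w_i$ and $w_{i'}$ are consecutive, and again the cycle bounds a face. A 4-cycle that avoids the fillings cannot use a subdivided edge, since $T_j$ is simple. It is therefore a 4-cycle of $\hat H$, and bounds a face of $\hat H$ all of whose corners survive. The corresponding edge of $G$ is intact, so this is also a face of the new quadrangulation. Thus $H_j$ is a reduced angle graph of the required kind.

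\emph{Patches.} For $w\in I_j$, let $U_w$ be the union of the triangles of $T_j$ at $w$ and the intact quadrilaterals with corner $w$. By the choice of $I_j$, these regions have disjoint interiors, and $U_w$ contains no other vertex of $I_j$. An edge that is intact in $T_j$ but not in $T_{j+1}$ is interior to one of the regions. Hence $H_j$ and $H_{j+1}$ agree outside the interiors of the regions. We define the patches as follows.
\begin{itemize}
\item In $H_j$, the patch $P_w$ consists of $w$, the subdivision vertices of the edges at $w$, and the fillings of the triangles at $w$. It is connected through $w$.
\item In $H_{j+1}$, every triangle of $T_{j+1}$ in $U_w$ is filled. The patch $P'_w$ consists of these fillings and the subdivision vertices of the new diagonals and of the edges in $U_w$ that have ceased to be intact. It is connected through these subdivision vertices.
\end{itemize}
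Both patches have bounded size and bounded degrees, which fixes $k$. All their outside neighbours are anchors in $U_w$. This gives conditions 1 and 2 of Definition~\ref{def:rel}.

Every anchor in $U_w$ is adjacent in $H_{j+1}$ to a filling in $P'_w$. In $H_j$, such an anchor is either adjacent to a filling in $P_w$, or is a corner of an intact quadrilateral at $w$. In the latter case its disc shares a contact point with $D_w$. This gives condition 3.
\end{proof}

\subsection{Result}

\begin{theorem}\label{thm:radii}
The vector $x^*$ can be computed with $\ell_\infty$-error $\eps$ by $O(\log^{10}n+\log(1/\eps))$ Laplacian solves, with $\Ot(n\log(1/\eps))$ further work and $\Ot(\log(1/\eps))$ further depth.
\end{theorem}
\begin{proof}
Construct the hierarchy of Lemma~\ref{lem:hier}. Since $H_m$ has constant size, its log-radii are bounded by a constant, and the zero vector is a guide for it. For $j=m,m-1,\dots,0$, apply Theorem~\ref{thm:guide} to $H_j$ and replace any positive entries of the result by $0$. If $j>0$, Corollary~\ref{cor:guide} turns this result into a guide for $H_{j-1}$. After $O(\log^{10}n)$ solves in total, we have a point $\bar x$ with $\norm{\bar x-x^*}_\infty\le1/2$.

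At such a point, every good edge has weight $\Omega(n^{-4})$ in the Jacobian of the original network $\cN$. By Lemma~\ref{lem:good}, the eigenvalues of this Jacobian lie between $\Omega(n^{-6})$ and $O(n)$. Lemma~\ref{lem:local}, with $\mu=\lambda=0$, now gives error $\eps$. Apart from the solve, each iteration in that lemma takes $O(n)$ work and $O(\log n)$ depth.
\end{proof}

\subsection{Computing the Locations of the Vertices}\label{sec:loc}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Place $p_{s_1}$ at the origin and $p_{s_2}$ at $(2,0)$. Apply Theorem~\ref{thm:radii} with error $\eps'$, a small constant multiple of $\eps/n^2$. This gives the radii.

If the kites of two edges $ab$ and $ac$ share a side, then the angle between these edges is $\arctan(r_b/r_a)+\arctan(r_c/r_a)$, and its sign is given by the embedding. The function $\arctan(e^y)$ is $\frac12$-Lipschitz, so we know this angle with error $O(\eps')$. The same holds for the angle between the horizontal axis and the first edge of $H$ at $s_1$. Summing along a spanning tree of the adjacency graph of the kites gives the directions of all edges of $H$ with error $O(n\eps')$.

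The edge $ab$ has length $\sqrt{r_a^2+r_b^2}<2$. We therefore know $p_b-p_a$ with relative error $O(n\eps')$. Summing these vectors along a spanning tree of $H$ gives all centers with additive error $O(n^2\eps')$. Both summations are fast procedures.

Finally, by \cite[Theorem 1.2]{PS}, a Laplacian solve can be carried out in $\Ot(n)$ work and polylogarithmic depth, with success probability at least $1/2$. Run $O(\log n+\log\log(1/\eps))$ independent copies in parallel, and keep the output $v$ that minimizes $v^\top Av-2y^\top v$. This output has the smallest error in the $A$-norm. A union bound shows that all solves succeed with high probability.
\end{proof}

\subsection{A Remark About Numerical Precision}\label{sec:prec}

We store a radius by its logarithm, and an edge vector by its direction and the logarithm of its length. All potentials, demands and matrix entries are then at most $n^{O(1)}$ in absolute value.

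Every numerical iteration is an instance of Lemma~\ref{lem:local}. It is a contraction, with room to spare, in a norm that is within a factor $n^{O(1)}$ of the Euclidean norm. Rounding the demands, the edge weights, the residuals and the iterates to $O(\log(n/\eps))$ bits therefore leaves the analysis intact. The combinatorial decisions are made exactly from the stored guide, which is allowed to have constant error. Thus $O(\log(n/\eps))$ bits per number suffice outside the Laplacian solver.

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
Rational linear systems can be solved exactly in NC \cite{Csa}. The elementary functions that we use can be evaluated to polynomially many bits in NC, by argument reduction and truncated power series. Hence, for any constant $c$, Theorem~\ref{thm:radii} gives $x^*$ with error $n^{-c}$ in NC.

Within $\ell_\infty$-distance $1/2$ of $x^*$, the Jacobian of $\cN$ has an inverse of norm $n^{O(1)}$, and has Lipschitz constant $n^{O(1)}$. A Newton step therefore takes an error $\zeta$ to at most $n^{O(1)}\zeta^2$. For large enough $c$, it follows that $O(\log(m+\log n))$ Newton steps with $O(m+\log n)$ bits reduce the error to $2^{-m}n^{-3}$. The centers are then computed as in Section~\ref{sec:loc}.
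\end{proof}

\section{Computing the Primal Circle Packing}

\begin{proof}[Proof of Theorem~\ref{thm:primal}]
We may assume that $G$ has at least two vertices. Add a new vertex joined to one vertex in each component of $G$, and embed the resulting connected planar graph by the parallel algorithm of \cite{RR}. In each face, with boundary walk $v_1\dots v_l$, insert a new cycle $w_1\dots w_l$. Join $w_i$ to $v_i$ and $v_{i+1}$, and add one more vertex joined to all the $w_i$.

These steps take $\Ot(n)$ work and polylogarithmic depth. They produce a simple triangulation with $O(n)$ vertices, which is 3-connected and contains $G$ as an induced subgraph. Apply Theorem~\ref{thm:main} or Theorem~\ref{thm:nc} to it. The discs of the vertices of $G$ form a circle packing of $G$, and their radii are at most $1$ by (P2).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ALOW} Z. Allen-Zhu, Y. Li, R. Oliveira, A. Wigderson. Much faster algorithms for matrix scaling. FOCS 2017.
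\bibitem{And} E. M. Andreev. On convex polyhedra in Lobachevskii spaces. \emph{Mat. Sb.} 81, 1970.
\bibitem{BZ} T. Ba, Z. Zhou. A gradient descent algorithm for computing circle patterns. arXiv:2512.10387, 2025.
\bibitem{BDEG} M. J. Bannister, W. E. Devanny, D. Eppstein, M. T. Goodrich. The Galois complexity of graph drawing. \emph{J. Graph Algorithms Appl.} 19, 2015.
\bibitem{BoS} A. I. Bobenko, B. A. Springborn. Variational principles for circle patterns and Koebe's theorem. \emph{Trans. Amer. Math. Soc.} 356, 2004.
\bibitem{BCD} A. Brandst\"adt, V. Chepoi, F. Dragan. Distance approximating trees for chordal and dually chordal graphs. \emph{J. Algorithms} 30, 1999.
\bibitem{BrS} G. R. Brightwell, E. R. Scheinerman. Representations of planar graphs. \emph{SIAM J. Discrete Math.} 6, 1993.
\bibitem{BGG} G. Brinkmann, S. Greenberg, C. Greenhill, B. D. McKay, R. Thomas, P. Wollan. Generation of simple quadrangulations of the sphere. \emph{Discrete Math.} 305, 2005.
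\bibitem{BCLL} S. Bubeck, M. B. Cohen, Y. T. Lee, Y. Li. An homotopy method for $\ell_p$ regression provably beyond self-concordance and in input-sparsity time. STOC 2018.
\bibitem{CKL} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
\bibitem{CMTV} M. B. Cohen, A. Madry, D. Tsipras, A. Vladu. Matrix scaling and balancing via box constrained Newton's method and interior point methods. FOCS 2017.
\bibitem{CdV} Y. Colin de Verdi\`ere. Un principe variationnel pour les empilements de cercles. \emph{Invent. Math.} 104, 1991.
\bibitem{CS} C. R. Collins, K. Stephenson. A circle packing algorithm. \emph{Comput. Geom.} 25, 2003.
\bibitem{Csa} L. Csanky. Fast parallel matrix inversion algorithms. \emph{SIAM J. Comput.} 5, 1976.
\bibitem{DK} N. Dadoun, D. G. Kirkpatrick. Parallel construction of subdivision hierarchies. \emph{J. Comput. System Sci.} 39, 1989.
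\bibitem{DLQ} S. Dong, Y. T. Lee, K. Quanrud. Computing circle packing representations of planar graphs. SODA 2020. arXiv:1911.00612.
\bibitem{FR} S. Felsner, G. Rote. On primal-dual circle representations. SOSA 2019.
\bibitem{FHKR} M. F\"urer, X. He, M.-Y. Kao, B. Raghavachari. $O(n\log\log n)$-work parallel algorithms for straight-line grid embeddings of planar graphs. SPAA 1992.
\bibitem{GPS} A. V. Goldberg, S. A. Plotkin, G. E. Shannon. Parallel symmetry-breaking in sparse graphs. \emph{SIAM J. Discrete Math.} 1, 1988.
\bibitem{HS} Z.-X. He, O. Schramm. Hyperbolic and parabolic packings. \emph{Discrete Comput. Geom.} 14, 1995.
\bibitem{HN} T. Hutchcroft, A. Nachmias. Uniform spanning forests of planar graphs. arXiv:1603.07320, 2016.
\bibitem{JaJ} J. J\'aJ\'a. \emph{An Introduction to Parallel Algorithms}. Addison-Wesley, 1992.
\bibitem{Kir} D. Kirkpatrick. Optimal search in planar subdivisions. \emph{SIAM J. Comput.} 12, 1983.
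\bibitem{Koe} P. Koebe. Kontaktprobleme der konformen Abbildung. \emph{Ber. Verh. S\"achs. Akad. Leipzig} 88, 1936.
\bibitem{LST} C.-H. Liu, A. Sidford, T.-W. Tu. Near-optimal parallel $M$-matrix scaling. arXiv:2610.22302, 2026.
\bibitem{MTTV} G. L. Miller, S.-H. Teng, W. Thurston, S. A. Vavasis. Separators for sphere-packings and nearest neighbor graphs. \emph{J. ACM} 44, 1997.
\bibitem{Moh93} B. Mohar. A polynomial time circle packing algorithm. \emph{Discrete Math.} 117, 1993.
\bibitem{Moh97} B. Mohar. Circle packings of maps: the Euclidean case. \emph{Rend. Sem. Mat. Fis. Milano} 67, 1997.
\bibitem{MS} R. C. Mullin, P. J. Schellenberg. The enumeration of c-nets via quadrangulations. \emph{J. Combin. Theory} 4, 1968.
\bibitem{OSC} G. L. Orick, K. Stephenson, C. Collins. A linearized circle packing algorithm. \emph{Comput. Geom.} 64, 2017.
\bibitem{PS} R. Peng, D. A. Spielman. An efficient parallel solver for SDD linear systems. STOC 2014. arXiv:1311.3286.
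\bibitem{RR} V. Ramachandran, J. Reif. Planarity testing in parallel. \emph{J. Comput. System Sci.} 49, 1994.
\bibitem{RS} B. Rodin, D. Sullivan. The convergence of circle packings to the Riemann mapping. \emph{J. Differential Geom.} 26, 1987.
\bibitem{Thu} W. P. Thurston. \emph{The Geometry and Topology of Three-Manifolds}, Chapter 13. Princeton lecture notes, 1980.
\bibitem{Vla} A. Vladu. Breaking the barrier of self-concordant barriers: faster interior point methods for $M$-matrices. STOC 2025.
\end{thebibliography}

\end{document}
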